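\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\renewcommand{\div}{\mathop{\rm div}\nolimits}
\renewcommand{\Re}{\mathop{\rm Re}}
\newcommand{\curl}{\mathop{\rm curl}}
\newcommand{\dist}{\mathop{\rm dist}}
\newcommand{\Char}{\mathop{\rm Char}}
\newcommand{\WF}{\mathop{\rm WF}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\title{A microlocal criterion of uniqueness for linear transport equations with half-differentiable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We consider the transport equation with a bounded solenoidal field $a(t,x)$. We show that uniqueness and renormalization of bounded solutions require a full derivative of $a$ only at the characteristic covectors, where $\tau+a\cdot\xi=0$. At all other covectors half a derivative is enough. For fields with prescribed range and wave front set we find the exact Sobolev exponent of uniqueness, which is either $1/2$ or $1$. In particular, for subsonic solutions $a$ of the wave equation in three dimensions, regularity $H^s$ guarantees uniqueness if and only if $s\ge1/2$. We also prove uniqueness of the Lagrangian flow for $H^{1/2}$ compressible flows with integrable vorticity.
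\end{abstract}

\section{Introduction}\label{sec1}

This paper concerns the Cauchy problem
\begin{equation}\label{1}
u_t+a(t,x)\cdot\nabla_x u=0,\qquad u(0,x)=u_0(x),
\end{equation}
in the half-space $\Pi=(0,+\infty)\times\R^n$. The field $a\in L^\infty(\R^{n+1},\R^n)$ is solenoidal, $\div_x a=0$, and may be discontinuous. We put $N=\|a\|_\infty$.

\begin{definition}\label{def1}
A \emph{generalized solution} (g.s.) of (\ref{1}) is a function $u\in L^1_{loc}(\bar\Pi)$ such that
$$
\int_\Pi u\,(f_t+a\cdot\nabla_xf)\,dtdx+\int_{\R^n}u_0(x)f(0,x)\,dx=0\qquad\forall f\in C_0^\infty(\bar\Pi).
$$
It is \emph{renormalized} if $g(u)$ is a g.s. with initial function $g(u_0)$ for every continuous $g$ for which both compositions are locally integrable.
\end{definition}

If all bounded g.s. are renormalized, then they are unique. For autonomous fields Panov \cite{Pa} proved that all g.s. in $L^2_{loc}$ are renormalized exactly when the closure $A$ of the operator $a\cdot\nabla$, defined on $C_0^1(\R^n)$, is skew-adjoint in $L^2(\R^n)$. See \cite{GKPZ} for the equivalence with uniqueness in both directions of time. This leaves the question of how to recognize uniqueness from the coefficients.

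The known general answers require essentially one derivative of $a$. The field should be Sobolev \cite{DiL} or $BV$ \cite{Amb}, or belong to a nearby class built from singular integrals \cite{BC,Ng} or from an Osgood modulus \cite{DF}. In the Sobolev case the optimal integrability was found recently in \cite{CS,Hu}. Less regularity is not enough in general: uniqueness fails for bounded fields \cite{Ai} and for H\"older fields of any exponent below $1$ \cite{DEIJ}. Positive results well below one derivative concern special situations. These include one-dimensional fields with a transversality property \cite{Br}, planar autonomous fields \cite{ABC}, Newton's equation \cite{CJ}, relativistic particles in a Maxwell field \cite{JM}, and random fields \cite{CHR}.

Our starting point is that a particle with velocity $v$ sees the harmonic $e^{i(\tau t+\xi\cdot x)}$ oscillate with frequency $\tau+v\cdot\xi$. To first order, this harmonic deforms the fluid permanently only if that frequency vanishes. We write $z=(t,x)$ and $\zeta=(\tau,\xi)$.

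\begin{definition}\label{def2}
Let $K(z)$ be the intersection of the essential ranges of $a$ over all neighborhoods of $z$. (If $a$ is continuous at $z$, then $K(z)=\{a(z)\}$.) The \emph{characteristic set} is
$$
\Char a=\{\ (z,\zeta)\ |\ \zeta\ne0,\ \ \tau+v\cdot\xi=0\mbox{ for some }v\in K(z)\ \}.
$$
A function $w$ belongs to a space $E$ \emph{microlocally at} $(z,\zeta)$ if near $z$ we have $w=w_1+w_2$, where $w_1\in E$ and $(z,\zeta)$ is not in the wave front set $\WF w_2$.
\end{definition}

Unless stated otherwise, function spaces refer to all the variables $(t,x)$.

\begin{theorem}\label{main1}
(i) Let $a=b+w$, where $b\in L^\infty\cap BV_{loc}$, $\div_xb\in L^1_{loc}$ and $w\in H^{1/2}_{loc}$. Suppose that $w\in W^{1,1}$ microlocally at every point of $\Char a$. Then bounded g.s. of (\ref{1}) are unique and renormalized.

(ii) Let $a\in C^{1/2}_{loc}$ be microlocally Lipschitz at every point of $\Char a$. Then exactly one integral curve of $a$ passes through each point, and all g.s. of (\ref{1}) are unique and renormalized. In the autonomous case the operator $A$ is skew-adjoint.
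\end{theorem}

Thus for a continuous field the full derivative is needed only near one hyperplane of covectors at each point. The next theorem shows that both amounts of regularity are optimal, whatever the directions of the singularities.

Let $G\subset\R^n$ be a nonempty open set and $\Gamma=-\Gamma$ a nonempty open cone in $\R^{n+1}\setminus\{0\}$. Denote by $\mathcal A^s(G,\Gamma)$ the class of bounded solenoidal fields $a\in H^s_{loc}$ with essential range in $G$ and with $\WF a\subset\R^{n+1}\times\Gamma$. We call the pair $(G,\Gamma)$ \emph{resonant} if $\tau+v\cdot\xi=0$ for some $v\in G$ and $\zeta\in\Gamma$.

\begin{theorem}\label{main2}
Let $n\ge3$. Bounded g.s. of (\ref{1}) are unique for every $a\in\mathcal A^s(G,\Gamma)$ if and only if
$$
s\ge1\ \mbox{ in the resonant case},\qquad s\ge1/2\ \mbox{ in the non-resonant case}.
$$
The same condition is necessary and sufficient for all bounded g.s. to be renormalized.
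\end{theorem}

Section~\ref{sec6} contains two applications. In Theorem~\ref{waves} we show that $1/2$ is the exact threshold for subsonic solutions of the wave equation. In Theorem~\ref{gas} we show that the irrotational part of a compressible flow needs only half a derivative.

\begin{remark}\label{rem1}
Theorem~\ref{main2} is a criterion for classes of fields. For an individual field the hypotheses of Theorem~\ref{main1} are sufficient but not necessary, as shear flows show. When $w=0$, part (i) is a case of Ambrosio's theorem \cite{Amb}, which needs no regularity in $t$.
\end{remark}

\begin{remark}\label{rem2}
The closest earlier results known to us are \cite{JM} and \cite{CHR}. The first exploits the gap between the speed of particles and the speed of light for the relativistic Vlasov equation; this gap is also the source of the non-resonant smoothing in \cite{BGP}. The second finds the threshold $1/2$ for random H\"older fields. Our hypotheses are deterministic, need no kinetic structure and include the endpoint.

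The proof combines a normal form with an endpoint version of Young's inequality \cite{Yo}. Counting the scales through which two trajectories separate is a variant of the logarithmic estimates of \cite{CDL,BC}. The anisotropic treatment of the $BV$ part follows the idea of \cite{Amb,Ng}. The counterexamples use the classical Stokes drift to produce alternating shears with random phases, as in the model of \cite{Pi}, arranged in a cascade as in \cite{DEIJ}.
\end{remark}

\section{Non-resonant fields}\label{sec2}

In this section and in Sections~\ref{sec3} and~\ref{sec5} the bounded field $a$ need not be solenoidal, unless we say so. Let $d=n+1$ and $D=-i\partial_z$. Fix a real radial function $\phi\in C_0^\infty(\{|\zeta|<2\})$ equal to $1$ for $|\zeta|\le1$, and put $S_k=\phi(2^{-k}D)$, $\Delta_k=S_k-S_{k-1}$.

We work with a condition that covers both Theorem~\ref{main1} and solutions of nonlinear systems. It says that, modulo an equation satisfied by the field, the field is a derivative along its own trajectories.

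\begin{definition}\label{def3}
The field $a$ satisfies condition $(N_1)$ in a bounded open set $\Omega\subset\R^d$ if there exist
\begin{itemize}
\item bounded compactly supported functions $U\in H^{1/2}(\R^d,\R^l)$ and $b\in BV(\R^d,\R^n)$ with $\div_xb\in L^1$;
\item a constant matrix $L$, a smooth vector function $F$ on $\R^l$, and a compact set $K\subset\R^l\times\R^n$;
\item matrices $m(\zeta)$, $q(p,\zeta)$, $\psi(p,\zeta)$, smooth for $p\in\R^l\times\R^n$ and $\zeta\ne0$, and positively homogeneous in $\zeta$ of degrees $0$, $0$, $-1$,
\end{itemize}
such that
\begin{gather}
a=LU+b\ \mbox{ and }\ (U,a)\in K\ \mbox{ a.e. in }\Omega,\label{2}\\
L=i(\tau+v\cdot\xi)\psi(p,\zeta)+q(p,\zeta)m(\zeta)F'(U^0)\quad\mbox{for }p=(U^0,v)\in K,\label{3}\\
2^k\|f_k\|_{L^1(\Omega)}\to0\ \mbox{ as }k\to\infty,\quad\mbox{where }f_k=m(D)\Delta_kF(U).\label{4}
\end{gather}
Condition $(N_\infty)$ is defined in the same way, with $b=0$, with $C^{1/2}$ in place of $H^{1/2}$, and with $\sup_k2^k\|f_k\|_{L^\infty(\Omega)}<\infty$ in place of (\ref{4}).
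\end{definition}

\begin{lemma}\label{lem1}
Under the hypotheses of part (i), respectively (ii), of Theorem~\ref{main1}, condition $(N_1)$, respectively $(N_\infty)$, holds near every point.
\end{lemma}

\begin{proof}
In case (ii) put $b=0$, $w=a$. Fix $z_0$ and a cut-off function $\chi$ equal to $1$ near $z_0$. Replace $b$ by $\chi b$, and take $U=\chi w$, $L=I$, $F(U)=U$.

Let $(z_0,\zeta_0)\in\Char a$. We can write $U=w_1+w_2$ with compactly supported terms as in Definition~\ref{def2}. Let $m_0$ be a smooth real function of degree $0$ with $m_0(\zeta_0)\ne0$, supported in a sufficiently narrow cone. Then $m_0(D)\Delta_kw_2=O(2^{-2k})$ uniformly near $z_0$. In case (i), $2^k\|m_0(D)\Delta_kw_1\|_1\le C\|\nabla w_1\|_1$, and the left-hand side tends to zero by density of smooth functions. In case (ii), $2^k\|m_0(D)\Delta_kw_1\|_\infty\le C$.

By compactness there are finitely many such functions $m_\nu$ for which
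$$
H=(\tau+v\cdot\xi)^2+|\zeta|^2\sum_\nu m_\nu(\zeta)^2>0\qquad(\zeta\ne0)
$$
for all $v\in K(z_0)$, and hence for all $v$ in a compact neighborhood of $K(z_0)$. That neighborhood contains almost all values of $a$ near $z_0$. Let $m$ be the column of the blocks $m_\nu I$. It remains to take $\psi=-i(\tau+v\cdot\xi)I/H$ and $q=|\zeta|^2m^T/H$, multiplied by a cut-off function of $v$.
\end{proof}

Suppose now that $(N_1)$ or $(N_\infty)$ holds in $\Omega$, and fix an open set $\Omega'\Subset\Omega$. Put
$$
V=(U,LU+b),\qquad S_kV=(U_k,a_k),\qquad w_k=L\Delta_kU,
$$
and $\kappa_k(z)=2^{kd}(1+2^k|z|)^{-d-2}$. We measure the oscillation of $U$ at scale $2^{-k}$ by
$$
\omega_k(z)=\inf_{c\in\R^l}\Bigl(\int\kappa_k(z-z')|U(z')-c|^2dz'\Bigr)^{1/2}.
$$
The function $\sigma_k\ge\omega_k$ is defined in the same way with $V$ in place of $U$. Both are bounded uniformly in $k$. The choice $c=U_k(z)$ gives the infimum up to a constant factor. Moreover, $\omega_k$, $\sigma_k$ and $\kappa_k*|f_k|$ \emph{vary slowly}: their values at points at distance $O(2^{-k})$ are comparable, since this is true of $\kappa_k$. On $\Omega'$ we set
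$$
\rho_k=\omega_k\,(\sigma_k+|a-a_k|)+\kappa_k*|f_k|.
$$

\begin{lemma}\label{lem2}
Under $(N_1)$,
\begin{equation}\label{5}
\sum_k2^k\|\omega_k\|_2^2<\infty,\qquad 2^k\|\rho_k\|_{L^1(\Omega')}\to0 .
\end{equation}
Under $(N_\infty)$, we have $\omega_k+|a-a_k|\le C2^{-k/2}$ and $\rho_k\le C2^{-k}$ on $\Omega'$.
\end{lemma}

\begin{proof}
Taking $c=U(z)$ gives $\|\omega_k\|_2^2\le\int\kappa_k(h)\|U(\cdot+h)-U\|_2^2\,dh$. Since $\sum_k2^k\kappa_k(h)\le C|h|^{-d-1}$, the series in (\ref{5}) is at most $C\|U\|_{H^{1/2}}^2$. Functions in $H^{1/2}$ and in $BV\cap L^\infty$ satisfy $\|V(\cdot+h)-V\|_2^2\le C|h|$. Hence $\|\sigma_k\|_2+\|V-S_kV\|_2\le C2^{-k/2}$, and the first term of $\rho_k$ is $o(2^{-k})$ in $L^1$.

For the second term we use (\ref{4}). The contribution of the complement of $\Omega$ is $O(2^{-2k})$, because the functions $f_k$ are uniformly bounded. The H\"older case follows in the same way from $|V(z+h)-V(z)|^2\le C|h|$.
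\end{proof}

The next statement is our main tool. Along curves which move with nearly the local velocity, $w_k$ and its gradient are time derivatives, up to errors of size $\rho_k$.

\begin{proposition}\label{pro1}
Let $X$, $Z$ be curves in $\R^n$ with Lipschitz constant at most $C_0$, such that $z(t)=(t,X(t))\in\Omega'$ and $|Z-X|\le C_02^{-k}$. Then for $\alpha=0,1$ there is a Lipschitz function $B(t)$ such that, for a.e. $t$,
\begin{gather}
2^k|B|+|\dot B|\le C\omega_k(z),\label{6}\\
\bigl|2^{-\alpha k}\nabla_x^\alpha w_k(t,Z)-\dot B\bigr|\le C\bigl(\rho_k(z)+\omega_k(z)\,|\dot Z-a_k(z)|\bigr).\label{7}
\end{gather}
The constant $C$ depends on $C_0$, but not on $k\ge1$ or on the curves.
\end{proposition}

\begin{proof}
For arbitrary $p=(U^0,v)$ let $h(p,\zeta)$ be the difference of the two sides of (\ref{3}). It is homogeneous of degree $0$. For $p$ in a bounded set and $|\zeta|=1$, each of its $\zeta$-derivatives is $O(\dist(p,K))$. Put $\Psi(\cdot\,;p)=\psi(p,D)\Delta_kU$. For each fixed $p$,
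\begin{equation}\label{8}
w_k=(\partial_t+v\cdot\nabla_x)\Psi+R,
\end{equation}
where
\begin{align*}
R={}&q(p,D)f_k+h(p,D)\Delta_kU\\
&-q(p,D)m(D)\Delta_k\bigl[F(U)-F(U^0)-F'(U^0)(U-U^0)\bigr].
\end{align*}
All operators here act on frequencies $|\zeta|\approx2^k$. They are convolutions with Schwartz kernels at scale $2^{-k}$, and they annihilate constants.

Let $z\in\Omega'$ and $p=S_kV(z)$, so that $v=a_k(z)$. Since $V\in K$ a.e. in $\Omega$, we have $\dist(p,K)\le C\sigma_k(z)$. The expression in square brackets is $O(|U-U^0|^2)$. Therefore, at all points within distance $C_02^{-k}$ of $z$, and for each fixed order $\beta$,
\begin{equation}\label{9}
|\nabla^\beta\Psi|+|\nabla^\beta\partial_p\Psi|\le C2^{(\beta-1)k}\omega_k(z),\qquad
|\nabla^\beta R|\le C2^{\beta k}\rho_k(z).
\end{equation}
Here $\nabla$ is the gradient in $(t,x)$ with $p$ fixed.

Now let $p(t)=S_kV(z(t))$. Then $|\dot p|\le C2^k\sigma_k(z)$. Define
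$$
B(t)=2^{-\alpha k}\Re\nabla_x^\alpha\Psi(t,Z(t);p(t)).
$$
Estimate (\ref{6}) follows from (\ref{9}). By the chain rule and (\ref{8}),
$$
2^{\alpha k}\dot B-\nabla_x^\alpha w_k=\Re\bigl[(\dot Z-v)\cdot\nabla_x\nabla_x^\alpha\Psi+\dot p\cdot\partial_p\nabla_x^\alpha\Psi-\nabla_x^\alpha R\bigr],
$$
and (\ref{9}) gives (\ref{7}).
\end{proof}

\section{The case of H\"older coefficients}\label{sec3}

Under $(N_\infty)$ the gradient of the smooth field $a_M$ may be of order $2^{M/2}$. Nevertheless, its flow stretches only at the rate $O(M)$.

\begin{lemma}\label{lem3}
Assume $(N_\infty)$. Let $X$ be a solution of $\dot X=a_M(t,X)$ with graph in $\Omega'$, and let $\dot h=\nabla_xa_M(t,X)h$. Then $|h(t)|\le Ce^{CM|t-s|}|h(s)|$, with $C$ independent of $M\ge1$ and $X$.
\end{lemma}

\begin{proof}
For $k\le M$ put $H_k(t)=\nabla_xa_k(t,X(t))$. Then $|H_k|\le C2^{k/2}$ and $H_k-H_{k-1}=\nabla_xw_k(t,X)$. Apply Proposition~\ref{pro1} with $Z=X$ and $\alpha=1$, and multiply by $2^k$. By Lemma~\ref{lem2} we obtain matrices $B_k(t)$ with
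$$
|B_k|\le C2^{-k/2},\qquad|\dot B_k-H_k+H_{k-1}|\le C.
$$
Fix $k_0$ such that $|B_k|\le1/2$ for $k>k_0$. We may assume $M>k_0$. Define $T_{k_0}=I$ and $T_k=(I+B_k)T_{k-1}$. These matrices and their inverses are uniformly bounded. The errors $E_k=\dot T_k-H_kT_k$ satisfy
$$
E_k=(I+B_k)E_{k-1}+\bigl(\dot B_k-H_k+H_{k-1}+B_kH_{k-1}-H_kB_k\bigr)T_{k-1}.
$$
The second term is bounded uniformly in $k$, so $|E_M|\le CM$. The vector $y=T_M^{-1}h$ solves $\dot y=-T_M^{-1}E_My$, and Gronwall's inequality completes the proof.
\end{proof}

\begin{theorem}\label{th3}
Let $(N_\infty)$ hold near every point. Then a solution of the continuity equation
\begin{equation}\label{10}
u_t+\div_x(au)=0
\end{equation}
is determined by its initial value in the class of signed measures $u(t)$ whose variation on each ball is locally integrable in $t$.
\end{theorem}

\begin{proof}
We take $u(t)$ continuous with values in distributions and suppose that $u(0)=0$. Fix $R>0$, and cover the compact cone $|x|\le R-(N+1)t$, $t\ge0$, by finitely many sets $\Omega'$. Suppose that $u(t_1)$ vanishes on the open section of the cone at time $t_1$. Let $t_1\le t_2\le t_1+\delta$, and let $\varphi$ be a test function supported in the open section at time $t_2$, with support of diameter at most $\delta$.

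Solve $f_t+a_M\cdot\nabla_xf=0$, $f(t_2)=\varphi$. If $\delta$ is small, we can use one set $\Omega'$ of the covering, and $|a_M|\le N+1$ there for large $M$. For $t_1\le t\le t_2$ the support of $f$ then stays in $\Omega'$ and in the cone. By Lemmas~\ref{lem2} and~\ref{lem3},
$$
|\langle u(t_2),\varphi\rangle|=\Bigl|\int_{t_1}^{t_2}\langle u(t),(a-a_M)\cdot\nabla_xf\rangle\,dt\Bigr|\le C(u,\varphi)\,2^{-M/2}e^{CM\delta}.
$$
This tends to zero as $M\to\infty$, provided that $\delta=\delta(R)$ is small. A partition of unity shows that $u(t_2)$ vanishes on its open section. In finitely many steps we exhaust the cone, and $R$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}(ii)]
By Lemma~\ref{lem1}, Theorem~\ref{th3} applies in both directions of time. Applied to Dirac masses, it gives uniqueness of integral curves. Hence the continuous field $a$ has a flow of homeomorphisms $X(t)$. The image of $u_0\,dx$ under $X(t)$ solves (\ref{10}), so it coincides with any g.s. having initial function $u_0$.

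The case $u\equiv1$ shows that the flow preserves Lebesgue measure. Therefore every g.s. has the form $u(t)=u_0\circ X(t)^{-1}$ and is renormalized. In the autonomous case $A$ is then skew-adjoint by the theorem of \cite{Pa} quoted in the Introduction.
\end{proof}

\section{Main result: the necessity}\label{sec4}

Let $n\ge3$ and write $y=x_3$. Put $\lambda_k=2^k$, and let $\nu_k=e_1$ for even $k$ and $\nu_k=e_2$ for odd $k$. Let $\theta_k$ be independent random phases, uniform on $[0,2\pi]$, and set
$$
E_k(x)=\exp i(\lambda_k\nu_k\cdot x+\theta_k).
$$
The index $k$ runs over $k\ge k_0$, where $k_0$ is large. Constants do not depend on $k$, $k_0$ or the phases. We use either the times $t_k=1/k$ or the times $t_k=y+1/k$, and write $t_\infty=\lim t_k$.

\begin{lemma}\label{lem4}
Let $a$ be a bounded continuous solenoidal field with $a_3=\dots=a_n=0$, depending continuously on the phases. Suppose that for $0\le t\le1$ and $0\le y\le1/2$:

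(a) $a=0$ for $t\le t_\infty$, and $a$ is Lipschitz in $(x_1,x_2)$ for $t\ge t_k$, for each $k$;

(b) $a$ does not depend on $\theta_k$ for $t\le t_{k+1}$;

(c) the flow from time $t_{k+1}$ to time $t_k$ has the form
$$
x\mapsto x+\nu_{k-1}\Re\bigl(c_k(y)E_k(x)\bigr)+O(\lambda_k^{-5/4}),
$$
where $c_k(y)$ is non-random and $|c_k(y)|\ge ck^4/\lambda_k$, $c>0$.

If $k_0$ is large, then for some choice of the phases bounded g.s. of (\ref{1}) are not unique.
\end{lemma}

\begin{proof}
Fix $m>k_0$ and $x\in Q=[0,1/2]^n$. Let the curves $X_m$, $Y_m$ rest at the points $x$ and $x+\pi\lambda_m^{-1}\nu_m$ until time $t_{m+1}$, and follow the flow afterwards. Put $d_k=\nu_k\cdot(Y_m-X_m)(t_{k+1})$, and call $k$ \emph{good} if $|\sin(\lambda_kd_k/2)|\ge k^{-4}$. The index $m$ is good.

Condition on the phases with indices greater than $k$. By (b) they determine both positions at time $t_{k+1}$. If $k$ is good, then (c) gives
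$$
\lambda_{k-1}d_{k-1}/2=\alpha+\beta\cos(\theta_k+\gamma)+O(\lambda_k^{-1/4}),
$$
where $\alpha,\beta,\gamma$ are fixed and $\beta=\frac12\lambda_k|c_k|\,|\sin(\lambda_kd_k/2)|\ge c/2$. The set of $s\in[-1,1]$ with $|\sin(\alpha+\beta s)|\le3k^{-4}$ has measure $O(k^{-4})$. The probability that $\cos(\theta_k+\gamma)$ falls in this set is $O(k^{-2})$. So $k-1$ fails to be good with conditional probability $O(k^{-2})$.

For large $k_0$ it follows that $k_0$ is good with probability at least $3/4$. In that event $\max_t|X_m-Y_m|\ge\delta_0:=k_0^{-4}\lambda_{k_0}^{-1}$. By Fubini's theorem and Fatou's lemma we can fix the phases so that, for infinitely many $m$, this inequality holds for $x$ in at least half of $Q$.

Let $\eta_m$ be the image of Lebesgue measure on $Q$ under $x\mapsto(X_m,Y_m)$. The curves are uniformly Lipschitz on $[0,1]$, so a subsequence of these $\eta_m$ converges weakly to a measure $\eta$. As $a$ is continuous, $\eta$ is carried by pairs of integral curves with $X(0)=Y(0)$. The flow preserves area in each plane parallel to $(e_1,e_2)$, so the distributions of $X(t)$ and $Y(t)$ have densities at most $1$. Finally, $X\ne Y$ on a set of positive measure.

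Choose a time $t'$ and disjoint balls $B$, $B'$ such that the set $\{X(t')\in B,\ Y(t')\in B'\}$ has positive measure, and restrict $\eta$ to it. The densities of $X(t)$ and $Y(t)$ are two different bounded g.s. with the same initial function. We continue them to $t>1$ by any bounded g.s., for example a weak limit of solutions with mollified coefficients.
\end{proof}

Fix a nonzero function $0\le\chi\in C_0^\infty((1/4,3/4))$. The function $\chi_k(s)=\chi(k(k+1)s-k)$ is supported in $(1/(k+1),1/k)$. The first example is
\begin{equation}\label{11}
a^{I}=\sum_{k\ge k_0}k^6\lambda_k^{-1}\chi_k(t)\,\nu_{k-1}\Re E_k(x).
\end{equation}
It clearly satisfies the hypotheses of Lemma~\ref{lem4} with $t_k=1/k$, and it belongs to $C^\alpha$ for all $\alpha<1$.

In the second example each shear is the drift produced by two fast waves. Put $\mu_k=k^2\lambda_k$ and $\gamma_k=(1+k^{-4})^{1/2}$, and let
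\begin{gather*}
G_k(t,y)=k^6\lambda_k^{-1/2}\chi_k(t-\gamma_ky)\,e^{i\mu_k(\gamma_kt-y)},\\
h_k(s)=\lambda_k^{-3/2}\chi_k(s)\cos(\gamma_k\mu_ks).
\end{gather*}
We define
\begin{equation}\label{12}
a^{II}=\sum_{k\ge k_0}\Bigl[\nu_{k-1}\Re\bigl((G_k+r_k)(t,y)E_k(x)\bigr)+\nu_k\,h_k'(t-y)\Bigr].
\end{equation}
The corrections $r_k$ will be needed only in Section~\ref{sec6}. When $r_k=0$, the $k$-th term is $O(k^6\lambda_k^{-1/2})$ and its gradient is $O(k^8\lambda_k^{1/2})$. In that case $a^{II}\in C^\alpha$ for all $\alpha<1/2$.

\begin{lemma}\label{lem5}
Let $r_k$ be non-random continuous functions with $\sum\|r_k\|_\infty<\infty$, and let $t_k=y+1/k$. Suppose that for $0\le t\le1$ and $0\le y\le1/2$,
\begin{equation}\label{13}
|r_k|\le Ck^6\lambda_k^{-3/2},\qquad r_k=0\ \mbox{ if }t\le t_{k+1}.
\end{equation}
Then $a^{II}$ satisfies the hypotheses of Lemma~\ref{lem4}.
\end{lemma}

\begin{proof}
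Each term is solenoidal. Since $\gamma_k-1\le k^{-4}$, both $G_k(\cdot,y)$ and $h_k(\cdot-y)$ are supported in $(t_{k+1},t_k)$. Together with (\ref{13}) this gives (a) and (b).

On $[t_{k+1},t_k]$ only the corrections with indices $\ge k$ are present, and their total size is $O(\varepsilon)$, where $\varepsilon=k^6\lambda_k^{-3/2}$. A trajectory starting at $x$ therefore satisfies
$$
\nu_k\cdot X(t)=\nu_k\cdot x+h_k(t-y)+e(t),\qquad|e|+|\dot e|\le C\varepsilon.
$$
Its final displacement along $\nu_k$ is $O(\varepsilon)$. Its final displacement along $\nu_{k-1}$ is
$$
\Re\Bigl(E_k(x)\int G_k\,e^{i\lambda_k(h_k+e)}dt\Bigr)+O(\varepsilon).
$$
We expand the exponential to first order. The quadratic remainder contributes $O(k^{18}\lambda_k^{-3/2})$. Integration by parts against the oscillating factor of $G_k$ shows that $\int G_k(1+i\lambda_ke)\,dt=O(\varepsilon)$. The remaining term is $c_k(y)=i\lambda_k\int G_k(t,y)h_k(t-y)\,dt$. Its two factors have the same frequency in $t$, so
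$$
|c_k(y)|=\frac{k^6}{2\lambda_k}\Bigl(\int\chi_k(t-\gamma_ky)\chi_k(t-y)\,dt+O(\mu_k^{-1})\Bigr)\ge\frac{ck^4}{\lambda_k}.
$$
This proves (c).
\end{proof}

\begin{proof}[Proof of the necessity in Theorem~\ref{main2}]
Take $r_k=0$. Each term of (\ref{11}) and (\ref{12}) is a sum of harmonics of frequency at least $2^k$, multiplied by amplitudes whose derivatives of any fixed order grow at most polynomially in $k$. Hence the wave front sets contain only the limiting directions of the frequencies. These are $\pm(0,e_1)$ and $\pm(0,e_2)$ for $a^I$, and $\pm(1,-e_3)$ for $a^{II}$. Both fields tend to zero uniformly as $k_0\to\infty$.

For $v\in G$ and an invertible matrix $R$, the transformation
$$
a(t,x)\mapsto v+Ra(t,R^{-1}(x-vt))
$$
preserves solenoidality, regularity and non-uniqueness. A covector $(\tau,\xi)$ for the new field corresponds to $(\tau+v\cdot\xi,R^T\xi)$ for the old one. The range of the new field lies in a compact subset of $G$ when $k_0$ is large.

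In the non-resonant case, take $(\tau,\xi)\in\Gamma$ with $\xi\ne0$, and choose $R$ with $R^T\xi=-(\tau+v\cdot\xi)e_3$. The transform of $a^{II}$ belongs to $\mathcal A^s(G,\Gamma)$ for all $s<1/2$.

In the resonant case, take $v\in G$ and $(\tau,\xi)\in\Gamma$ with $\tau+v\cdot\xi=0$. Choose $R$ so that $(R^T)^{-1}e_1$ and $(R^T)^{-1}e_2$ are both close to $\xi$. The transform of $a^I$ belongs to $\mathcal A^s(G,\Gamma)$ for all $s<1$.

Since uniqueness fails for these fields, so does renormalization.
\end{proof}

\begin{remark}\label{rem3}
Let $u\ne0$ be a bounded g.s. for $a^{II}$ with zero initial function, extended by zero to negative times. Let $0\ne g\in C_0^\infty((-1,0))$. Then $u(x_0,x)g(x_0-t)$ is a nonzero g.s. with zero initial function for the autonomous field $(1,a^{II}(x_0,x))$ on $\R^{n+1}$. Thus the exponent $1/2$ in Theorem~\ref{main1}(ii) is also optimal for the skew-adjointness of $A$.
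\end{remark}

\section{Main result: the sufficiency}\label{sec5}

At the regularity $H^{1/2}$ the products $T_k$ of Section~\ref{sec3} are no longer under control. Instead we estimate separately each time interval on which the distance between two trajectories doubles.

For a function $\delta$ on an interval $I$, let $[\delta]_I$ be its $2$-variation, that is, the supremum of $(\sum_\nu|\delta(s_{\nu+1})-\delta(s_\nu)|^2)^{1/2}$ over finite increasing sequences in $I$.

\begin{lemma}\label{lem6}
Let $B$ and $\delta$ be Lipschitz on an interval $J$, and let $2^k|B|+|\dot B|\le\omega$. Suppose that $\omega(t)\le C_0\omega(s)$ for $|t-s|\le2^{1-k}$. Then
$$
2^k\Bigl|\int_J\dot B\,\delta\,dt\Bigr|\le C\Bigl(2^k\int_J\omega^2dt\Bigr)^{1/2}\Bigl(\sup_J|\delta|+[\delta]_J\Bigr).
$$
\end{lemma}

\begin{proof}
If $|J|\le2^{-k}$, this is the Cauchy--Schwarz inequality. Otherwise divide $J$ into intervals $J_\nu=[s_\nu,s_{\nu+1}]$ with lengths between $2^{-k}$ and $2^{1-k}$. Summation by parts gives
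$$
\int_J\dot B\delta\,dt=B\delta\Big|_{\partial J}-\sum_\nu B(s_{\nu+1})\bigl(\delta(s_{\nu+1})-\delta(s_\nu)\bigr)+\sum_\nu\int_{J_\nu}\dot B\,\bigl(\delta-\delta(s_\nu)\bigr)dt.
$$
Apply the Cauchy--Schwarz inequality to the sums, and use the bound $\sum_\nu\sup_{J_\nu}\omega^2\le C2^k\int_J\omega^2dt$.
\end{proof}

The $BV$ part is made small by a change of norm.

\begin{lemma}\label{lem7}
Let $b$ be as in Definition~\ref{def3}, and let $\varepsilon>0$. There exist a continuous matrix function $P(z)$, bounded together with its inverse, a constant $\Lambda$, and functions $\beta_j\ge0$ with $\|\beta_j\|_{L^1(\R^d)}\le\varepsilon$, which have the following property. For every $z_*$, all large $j$, and all points $(t,x)$, $(t,y)$ near $z_*$ and outside a fixed null set, the inequality $|P(z_*)(x-y)|\le2^{-j}$ implies
\begin{equation}\label{14}
|P(z_*)(b(t,x)-b(t,y))|\le2^{-j}\bigl(\Lambda+\beta_j(t,x)+\beta_j(t,y)\bigr).
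\end{equation}
\end{lemma}

\begin{proof}
Alberti's theorem \cite{Al} states that the density of the singular part of the derivative of a $BV$ map, with respect to its variation, has rank one. So the density of $D_x^sb$ has the form $e\otimes\nu$ with unit vectors $e$, $\nu$. They are orthogonal because $\div_xb\in L^1$. For $S=s\,\nu\otimes\nu$ we have $e^S(e\otimes\nu)e^{-S}=e^{-s}e\otimes\nu$.

Take $s$ large. Then approximate $S$, in measure with respect to $|D_x^sb|$, by a continuous symmetric matrix function $\tilde S$ with the same bound, and put $P=e^{\tilde S}$. In this way the singular part of $|P\,D_xb\,P^{-1}|$ is made arbitrarily small. Truncating the absolutely continuous part, we get
$$
|P\,D_xb\,P^{-1}|\le\Lambda'\,dtdx+\mu_t(dx)\,dt,
$$
where the last measure has arbitrarily small mass.

For $f\in BV(\R^n)$ and Lebesgue points $x$, $y$ with $|x-y|\le r$, the Poincar\'e inequality on dyadic balls gives the classical estimate
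\begin{gather*}
|f(x)-f(y)|\le C_n(\mathcal I(x)+\mathcal I(y)),\\
\mathcal I(x)=\int_{|x-x'|\le2r}|x-x'|^{1-n}\,|Df|(dx').
\end{gather*}
We apply it to $f=P(z_*)b(t,P(z_*)^{-1}\,\cdot\,)$ with $r=2^{-j}$. Near $z_*$ and for large $j$, we may replace $P(z_*)$ by $P(t,x')$ in the resulting integrals, at the cost of a dimensional constant. This gives (\ref{14}) with $\Lambda=C_n'\Lambda'$ and
$$
\beta_j(t,x)=\frac{C_n'}{r}\int_{|P(t,x')(x-x')|\le4r}\frac{\det P(t,x')}{|P(t,x')(x-x')|^{n-1}}\,\mu_t(dx').
$$
Integrating first in $x$, we see that $\|\beta_j\|_1$ is a dimensional constant times the mass of $\mu_t\,dt$.
\end{proof}

From now on $a$ is a Borel representative with $|a|\le N$.

\begin{proposition}\label{pro2}
Let $(N_1)$ hold near every point of $[0,T]\times\R^n$. Let $\eta$ be a finite measure on pairs $(X,Y)$ of integral curves of $a$ on $[0,T]$. Suppose that the distributions of $X(t)$ and $Y(t)$ have densities bounded uniformly in $t$. If $X(0)=Y(0)$ $\eta$-a.e., then $X=Y$ $\eta$-a.e. The same is true if $X(T)=Y(T)$ $\eta$-a.e.
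\end{proposition}

\begin{proof}
The two statements are symmetric, and we prove the first. Suppose that it fails. For a pair with $X\ne Y$, let $[0,t_*]$ be the largest initial interval on which $X=Y$, and put $z_*=(t_*,X(t_*))$. After restricting and normalizing $\eta$, we may assume that it is a probability measure and that $z_*$ always lies in one set $\Omega'\Subset\Omega$, where $(N_1)$ holds in $\Omega$. Let $C_\eta$ bound the densities.

Apply Lemma~\ref{lem7} with $\varepsilon=1/(8C_\eta)$. Below, the constants $C$ may depend on $P$ and $\Lambda$, but not on the pair or on $j$, $k$. By the density bound, almost every curve spends no time in any given null set.

Put $\delta(t)=P(z_*)(X(t)-Y(t))$. For large $j$ let $t_j$ be the first time at which $|\delta|=2^{-j}$, and let $I_j=[t_{j+1},t_j]$. These intervals do not overlap, and $t_j\downarrow t_*$. There is an index $j_0$, depending on the pair, such that for $j\ge j_0$ both graphs over $I_j$ lie in $\Omega'$ and (\ref{14}) applies. For a union $J$ of subintervals of these intervals, define the additive quantities
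\begin{align*}
e_k(J)&=2^k\int_J\bigl(\omega_k(t,X)^2+\omega_k(t,Y)^2\bigr)dt,\\
g_k(J)&=2^k\int_J\bigl(\rho_k(t,X)+\rho_k(t,Y)\bigr)dt,\\
\beta_j(J)&=\int_J\bigl(\beta_j(t,X)+\beta_j(t,Y)\bigr)dt.
\end{align*}

\emph{Step 1: one doubling.} Fix $j\ge j_0$ and put $r=2^{-j}$, $Q=[\delta]_{I_j}$. Then $|\delta|\le r$ on $I_j$, and $r/2\le Q<\infty$. For an interval $J\subset I_j$ we estimate $\int_J\dot\delta\,dt$ using the decomposition
$$
a=b+LS_0U+\sum_{k\ge1}w_k .
$$
The series converges absolutely in $L^1(\Omega')$, so along almost every pair it may be integrated term by term. The function $LS_0U$ is Lipschitz. By (\ref{14}), the first two terms contribute at most $Cr|J|+r\beta_j(J)$.

For $k>j$ we treat the curves separately. Apply Proposition~\ref{pro1} with $\alpha=0$ and $Z=X$, and Lemma~\ref{lem6} with a constant in place of $\delta$. Do the same for $Y$. This gives
$$
\Bigl|\int_Jw_k(t,X)\,dt\Bigr|+\Bigl|\int_Jw_k(t,Y)\,dt\Bigr|\le C2^{-k}\bigl(e_k(J)^{1/2}+g_k(J)\bigr).
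$$

For $k\le j$ we write
$$
w_k(t,X)-w_k(t,Y)=\int_0^1\nabla_xw_k(t,Z_s)\,(X-Y)\,ds,\qquad Z_s=sX+(1-s)Y.
$$
Here $|Z_s-X|\le C2^{-k}$ and
$$
|\dot Z_s-a_k(t,X)|\le|a-a_k|(t,X)+|a-a_k|(t,Y)+C\sigma_k(t,X).
$$
Since $\omega_k$ varies slowly, the right-hand side of (\ref{7}) is at most $C(\rho_k(t,X)+\rho_k(t,Y))$. Proposition~\ref{pro1} with $\alpha=1$ and Lemma~\ref{lem6} now give
$$
\Bigl|\int_J\bigl(w_k(t,X)-w_k(t,Y)\bigr)dt\Bigr|\le C(r+Q)e_k(J)^{1/2}+Crg_k(J).
$$

Put $\pi_{jk}=\min(1,2^{j-k})$. Since $r\le2Q$, these estimates add up to
$$
\frac1Q\Bigl|\int_J\dot\delta\,dt\Bigr|\le C\sum_k\pi_{jk}\bigl(e_k(J)^{1/2}+g_k(J)\bigr)+C|J|+2\beta_j(J).
$$
Take the $\ell^2$ norm over the intervals $J$ of a partition of $I_j$. We use Minkowski's inequality, the additivity of $e_k$, and, for the other terms, the bound of the $\ell^2$ norm by the $\ell^1$ norm. The supremum of the left-hand side over all partitions equals $1$. Thus
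\begin{equation}\label{15}
1\le C\sum_k\pi_{jk}\bigl(e_k(I_j)^{1/2}+g_k(I_j)\bigr)+C|I_j|+2\beta_j(I_j).
\end{equation}

\emph{Step 2: many doublings.} Let $I=\bigcup_{j\ge j_0}I_j$, and sum (\ref{15}) over $j_0\le j\le M$. We have $\pi_{jk}\le\pi_{Mk}$ and $\sum_{j\le M}e_k(I_j)^{1/2}\le(Me_k(I))^{1/2}$. Hence
$$
(M-j_0)^+\le C\sum_k\pi_{Mk}\bigl(\sqrt M\,e_k(I)^{1/2}+g_k(I)\bigr)+CT+2\sum_{j=j_0}^M\beta_j(I_j).
$$
Integrate with respect to $\eta$ and use the density bound. With $\varepsilon_k=2^{k/2}\|\omega_k\|_2$ we obtain
\begin{align*}
\int(M-j_0)^+d\eta\le{}&C\sqrt M\sum_k\pi_{Mk}\varepsilon_k+C\sum_k\pi_{Mk}2^k\|\rho_k\|_{L^1(\Omega')}\\
&+CT+4C_\eta\varepsilon M.
\end{align*}
By (\ref{5}) the sequence $\varepsilon_k$ is in $\ell^2$, so $\sum_k\pi_{Mk}\varepsilon_k=o(\sqrt M)$. The second sum is $o(M)$, also by (\ref{5}). Dividing by $M$ and letting $M\to\infty$, we get $1\le4C_\eta\varepsilon=1/2$, a contradiction.
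\end{proof}

We pass to solutions by Ambrosio's superposition principle, see \cite{AC}. It states that a nonnegative weakly continuous solution $u(t)\,dx$ of (\ref{10}) with bounded $a$ is the distribution of $X(t)$ under some measure on integral curves. It is usually formulated for finite mass. Its proof by mollification applies equally to bounded densities, since all curves involved have Lipschitz constant at most $N$.

\begin{theorem}\label{th5}
Let $(N_1)$ hold near every point of $[0,T]\times\R^n$, and let (\ref{10}) have a solution $\varrho$ with $0<c\le\varrho\le C$. Then there is a family of integral curves $X(t,x)$, $X(0,x)=x$, which carries $\varrho(0)\,dx$ to $\varrho(t)\,dx$. It is unique up to a null set of $x$, and the maps $X(t)$ are invertible up to null sets. Every bounded solution of (\ref{10}) is given by
\begin{equation}\label{16}
u(t)=\varrho(t)\,\Bigl(\frac{u(0)}{\varrho(0)}\Bigr)\circ X(t)^{-1}.
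\end{equation}
\end{theorem}

\begin{proof}
Adding a multiple of $\varrho$, we may assume that $u\ge\varrho$. Represent $\varrho$ and $u$ by measures on curves, and let $\eta_x$ and $\eta_x'$ be their conditional probabilities given the initial point. For each $R$, Proposition~\ref{pro2} applies to $\int_{|x|<R}\eta_x\otimes\eta_x'\,\varrho(0,x)\,dx$. Hence for a.e. $x$ the measures $\eta_x$ and $\eta_x'$ are the same Dirac mass, at a curve $X(\cdot,x)$. This proves existence and uniqueness of the flow, and shows that it carries $u(0)\,dx$ to $u(t)\,dx$.

Next condition the measure representing $\varrho$ on the position at time $t$, and couple it with itself. The backward part of Proposition~\ref{pro2} on $[0,t]$ shows that this position determines the initial point. So $X(t)$ is invertible, and (\ref{16}) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}(i) and of the sufficiency in Theorem~\ref{main2}]
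By Lemma~\ref{lem1} we may apply Theorem~\ref{th5} with $\varrho\equiv1$. Every bounded g.s. equals $u_0\circ X(t)^{-1}$, so it is unique and renormalized.

If $(G,\Gamma)$ is not resonant and $a\in\mathcal A^s(G,\Gamma)$ with $s\ge1/2$, then $\WF a$ does not meet $\Char a$. Theorem~\ref{main1}(i) applies with $b=0$. If $s\ge1$, it applies for every pair $(G,\Gamma)$, because $H^1_{loc}\subset W^{1,1}_{loc}$.
\end{proof}

\section{Waves and compressible flows}\label{sec6}

We first consider fields that solve the wave equation and move more slowly than the waves.

\begin{theorem}\label{waves}
Let $a$ be a solenoidal field with $a_{tt}=\Delta_xa$ in $\R^{n+1}$ and $\|a\|_\infty<1$. If $a\in H^{1/2}_{loc}$, then bounded g.s. of (\ref{1}) are unique and renormalized. If $a\in C^{1/2}_{loc}$, the same holds for all g.s.

For $n\ge3$ there are such fields, with arbitrarily small $\|a\|_\infty$ and belonging to $C^\alpha$ for every $\alpha<1/2$, for which bounded g.s. are not unique.
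\end{theorem}

\begin{proof}
By microlocal elliptic regularity, $|\tau|=|\xi|$ on $\WF a$. On $\Char a$ we have $|\tau|\le N|\xi|<|\xi|$. So the first part follows from Theorem~\ref{main1}.

For the second part we correct (\ref{12}) to an exact solution. The terms $h_k'(t-y)$ already solve the wave equation. Let $g_k(t,y)$ be the solution of
$$
g_{tt}-g_{yy}+\lambda_k^2g=0
$$
with the same Cauchy data at $t=0$ as $G_k$, and put $r_k=g_k-G_k$. Then $g_kE_k$ solves the wave equation.

Since $(\gamma_k^2-1)\mu_k^2=\lambda_k^2$, a direct calculation gives
$$
(\partial_t^2-\partial_y^2+\lambda_k^2)G_k=-k^2\lambda_k^{-1/2}\chi_k''(t-\gamma_ky)\,e^{i\mu_k(\gamma_kt-y)}.
$$
We measure functions of $y$ by the $L^1$ norm of their Fourier transform. This norm dominates the uniform norm and is invariant under translations, dilations and modulations. In this norm the right-hand side is $O(k^6\lambda_k^{-1/2})$. By Duhamel's formula, $|r_k|\le Ck^6\lambda_k^{-3/2}$ for $0\le t\le1$. The formula for the homogeneous equation gives, for all $t$,
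$$
\lambda_k|g_k|+|\partial_tg_k|+|\partial_yg_k|\le Ck^8\lambda_k^{1/2}.
$$
Hence the field (\ref{12}) belongs to $C^\alpha$ for all $\alpha<1/2$, and it is small when $k_0$ is large.

The Cauchy data of $g_k$ are supported in $y\le-1/(k+1)$. By finite speed of propagation, $g_k=0$ for $0\le t\le y+1/(k+1)$. Thus (\ref{13}) holds, and Lemmas~\ref{lem4} and~\ref{lem5} give non-uniqueness.
\end{proof}

Condition $(N_1)$ also holds for compressible flows. Here no restriction on the speed is needed.

\begin{theorem}\label{gas}
Suppose that in a neighborhood of $[0,T]\times\R^n$ the functions $\varrho$ and $a$ belong to $L^\infty\cap H^{1/2}_{loc}$ and satisfy
$$
\varrho\ge c>0,\qquad\varrho_t+\div_x(\varrho a)=0,\qquad\curl a\in L^1_{loc}.
$$
Then the conclusions of Theorem~\ref{th5} hold.
\end{theorem}

\begin{proof}
We verify $(N_1)$ near a given point. Let $U$ be $(\varrho,a)$ multiplied by a cut-off function. Take $b=0$, $L(\varrho,v)=v$ and $F(\varrho,v)=(\varrho,\varrho v,v)$, and define $m$ so that
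$$
m(\zeta)F=|\zeta|^{-1}\bigl(\tau\varrho+\xi\cdot\varrho v,\ \xi\wedge v\bigr).
$$
Up to a constant factor, $f_k$ is obtained by applying $|D|^{-1}\Delta_k$ to a compactly supported distribution which equals $(0,\curl a)\in L^1$ near the point. This gives (\ref{4}).

Let $p=((\varrho,v),v)$ with $\varrho\ge c$, and put $\ell=\tau+v\cdot\xi$. On a vector $(\varrho',v')$ the linearized symbol is
$$
|\zeta|\,mF'(\varrho',v')=(\ell\varrho'+\varrho\,\xi\cdot v',\ \xi\wedge v')=:(s_0,s),
$$
where $s_{ij}=\xi_iv'_j-\xi_jv'_i$. Therefore
$$
(\ell^2+|\xi|^2)\,v_j'=\ell\Bigl(\ell v_j'-\frac{\xi_j\varrho'}{\varrho}\Bigr)+\frac{\xi_j}{\varrho}\,s_0+\sum_i\xi_is_{ij}.
$$
Since $\ell^2+|\xi|^2>0$ for $\zeta\ne0$, dividing by this factor gives an identity of the form (\ref{3}). A cut-off in $\varrho$ makes its coefficients smooth for all $p$.
\end{proof}

\begin{corollary}\label{cor1}
Let $(\varrho,a)$ be a bounded weak solution of the barotropic Euler equations with a $C^1$ pressure law, in a neighborhood of $[0,T]\times\R^n$. Suppose that $\varrho\ge c>0$, that the vorticity is locally integrable, and that locally $\varrho,a\in L^2_tH^{1/2}_x$. Then the velocity has a unique flow in the sense of Theorem~\ref{th5}, and the flow is invertible.
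\end{corollary}

\begin{proof}
Only the regularity in time has to be checked. Let $W$ be $(\varrho,\varrho a)$ multiplied by a cut-off function. The equations give $W_t=\div_x\Phi+g$, where $W,\Phi\in L^2_tH^{1/2}_x$ and $g\in L^2$. Hence
$$
|\tau|\,|\widehat W|^2\le\bigl(|\xi|\,|\widehat\Phi|+|\widehat g|\bigr)|\widehat W|,
$$
and the right-hand side is integrable. So $W\in H^{1/2}$. As $\varrho\ge c$, it follows that $\varrho,a\in H^{1/2}_{loc}$, and Theorem~\ref{gas} applies.
\end{proof}

Jump discontinuities do not belong to $H^{1/2}$, so Theorem~\ref{gas} and its corollary do not cover shocks. In Theorem~\ref{main1} jumps are allowed through the term $b$.

\end{document}
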